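\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\tp}{\mathsf{T}}

\title[Isolation of the second eigenspace]{Isolation of the second eigenspace of the interchange process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
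Belotserkovskiy and Chen proved that, on every connected weighted graph except the uniform $4$-cycle, the spectral gap $\gamma$ of the interchange process occurs only in the standard representation.
We determine how far above $\gamma$ the other nontrivial representations begin.
On $n\geq5$ vertices they are separated from $\gamma$ by a factor at least $1+c$, with $c>0$ absolute, and the optimal factor is $2-\Theta(1/\log^2n)$.
A representation with $k$ boxes below its first row has no eigenvalue below $k\gamma/288$, and none below $(1-o(1))k\gamma$ when $k=o(n)$.
We also show that every inequality between two graph Laplacians passes to the interchange operators, up to a factor $144$.
This proves a comparison conjecture of Hermon and Salez and a mixing-time conjecture of Oliveira.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Two particles and an example}

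Let $G$ be a connected graph on $[n]=\{1,\ldots,n\}$ with edge weights $c_{xy}\geq0$, and let $\gamma$ be the second eigenvalue of its Laplacian $\cL_G$.
Place two exclusion particles on $G$.
An observable is then a symmetric matrix $F$ with zero diagonal.
The observables $F_{xy}=u_x+u_y$, $x\neq y$, reproduce the spectrum of $\cL_G$, and the remaining eigenvalues come from matrices with zero row sums.
For independent particles these eigenvalues would be at least $2\gamma$.
Exclusion can pull them down.

\begin{example}
\label{ex:cycle}
Start from the complete graph $K_n$, $n\geq4$, with unit weights.
Delete the edges $12$ and $34$, and double the weights of $13$, $14$, $23$ and $24$.
Then $\cL_G=\cL_{K_n}+aa^\tp$ with $a=e_1+e_2-e_3-e_4$, so $\gamma=n$.
The matrix
\[
F=(e_1-e_2)(e_3-e_4)^\tp+(e_3-e_4)(e_1-e_2)^\tp
\]
is a two-particle eigenvector with eigenvalue $2n-4$.
Its ratio to $\gamma$ is $2-4/n$.
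For $n=4$ the graph is the uniform $4$-cycle and the ratio is $1$.
\end{example}

Caputo, Liggett, and Richthammer \cite{CLR} proved that such a ratio is never below $1$, even for the interchange process, in which every vertex carries a distinct particle.
Belotserkovskiy and Chen \cite{BC} proved that only the uniform $4$-cycle attains $1$.
Their theorem is qualitative: it leaves open whether graphs on five or more vertices can come arbitrarily close to equality.
We show that they cannot.
The worst ratio on $n$ vertices in fact tends to $2$, though much more slowly than Example~\ref{ex:cycle} suggests.

\subsection{Known comparison results}

The interchange operator $L_{K_n}$ of the complete graph was diagonalized by Diaconis and Shahshahani \cite{DS}, so it is natural to compare $L_G$ with it.
Hermon and Salez \cite[Conjecture 2]{HS} conjectured that $L_G$ dominates an absolute multiple of $(\gamma/n)L_{K_n}$, and proved this for products of graphs of a fixed size.
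Alon and Kozma \cite{AK} had obtained a comparison in which, for regular graphs, a mixing time of the random walk replaces $1/\gamma$.
The conjecture implies Oliveira's conjecture that the interchange process mixes in time $O(\gamma^{-1}\log n)$; see \cite{Oliveira} and \cite[Conjecture 1]{HS}.

Two recent papers come closest to ours.
Hermon, Kozma, and Salez \cite[Corollary 4]{HKS} proved the comparison with constant $1-o(1)$ for the exclusion process with $o(n)$ particles, assuming that return probabilities are $O(1/n)$ at times of order $1/\gamma$.
This hypothesis fails for bounded-degree expanders and for the hypercube.
Alon \cite[Theorem 1.7]{Alon} proved, for all graphs, the lower bound $ck\gamma$ in representations with $k\leq n/2$ boxes below the first row.
He obtained the mixing bound $O(\gamma^{-1}\log^2n)$, and showed that a conjectural comparison between representations would remove both the restriction on $k$ and the extra logarithm.
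We remove both unconditionally, and we dispense with the hypothesis on return probabilities.

\subsection{The spectral gap theorem as an embedding problem}

A vector $f$ in a representation of $\Sn$ defines a distance on the vertices, namely the amount by which the transposition $(x,y)$ moves $f$.
A $1$-Lipschitz map from this metric space to Euclidean space bounds the energy of $f$ from below, on every graph at once.
In this language the octopus inequality of \cite{CLR} says that partially defined Lipschitz maps can be extended.
Its role is that of nonnegative curvature in the Kirszbraun theorem of Lang and Schroeder \cite{LS}.
Most of our work consists of constructing good Lipschitz maps.
We also use the heat-kernel smoothing of \cite{HKS}.
Treating one particle at a time, at the cost of a collision term, follows \cite{HKS,Alon}.
The new difficulty is to handle particles that stay close together.

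\section{Setup and main results}

\subsection{Operators and energies}

The \emph{interchange operator} of $G$ is
\[
L_G=\sum_{x<y}c_{xy}\bigl(\Id-(x,y)\bigr).
\]
It acts on every real orthogonal representation of $\Sn$, and on $\R^n$ it is $\cL_G$.
We write $A\preceq B$ when $B-A$ is positive semidefinite; for interchange operators this refers to the regular representation, and hence to every representation.
For a vector $f$ set
\[
d_f(x,y)=\tfrac12\|f-(x,y)f\|^2,
\qquad
\cE_G(f)=\langle f,L_Gf\rangle=\sum_{x<y}c_{xy}\,d_f(x,y).
\]
For a map $v$ from $[n]$ to a Euclidean space, the Poincar\'e inequality reads
\begin{equation}
\label{eq:poincare}
\cE_G(v):=\sum_{x<y}c_{xy}\|v_x-v_y\|^2\geq\gamma\Var(v),
\qquad
\Var(v):=\sum_x\|v_x\|^2-\frac1n\Bigl\|\sum_xv_x\Bigr\|^2.
\end{equation}
A map $v$, defined on all or part of $[n]$, is a \emph{contraction for $f$} if $\|v_x-v_y\|^2\leq d_f(x,y)$ on its domain.
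A contraction on $[n]$ gives $\cE_G(f)\geq\gamma\Var(v)$.

\subsection{Specht modules}

Let $S^\mu$ be the Specht module of a partition $\mu\vdash n$; see \cite{Sagan} for Young's rule and the branching rule.
We realize $S^{(n-2,2)}$ as the symmetric matrices with zero diagonal and zero row sums.
Any symmetric matrix $F$ with zero diagonal is regarded as a function on pairs, with $\|F\|^2=\sum_{x<y}F_{xy}^2$.
Writing $F_x$ for its row $x$, we have
\begin{equation}
\label{eq:dF}
d_F(x,y)=\sum_{z\neq x,y}(F_{xz}-F_{yz})^2=\|F_x-F_y\|^2-2F_{xy}^2.
\end{equation}

Let $\lambda_{\min}(L_G,S^\mu)$ be the least eigenvalue of $L_G$ on $S^\mu$, so that $\gamma=\lambda_{\min}(L_G,S^{(n-1,1)})$.
Define
\[
\rho(\mu)=\inf_G\frac{\lambda_{\min}(L_G,S^\mu)}{\lambda_{\min}(L_G,S^{(n-1,1)})},
\qquad
\rho_n=\min_{\mu\neq(n),\,(n-1,1)}\rho(\mu),
\]
where $G$ ranges over all connected weighted graphs on $[n]$.
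The spectral gap theorem of \cite{CLR} says that $\rho(\mu)\geq1$ for $\mu\neq(n)$, and Example~\ref{ex:cycle} gives $\rho_4=1$.
The module $S^{(n-k,1^k)}$ is the $k$th exterior power of $S^{(n-1,1)}$.
Since $\Id-(x,y)$ has rank one on $S^{(n-1,1)}$, the eigenvalues on the exterior power are sums of $k$ nonzero eigenvalues of $\cL_G$ \cite{Bacher}.
Hence
\begin{equation}
\label{eq:hook}
\rho\bigl((n-k,1^k)\bigr)\geq k.
\end{equation}

\subsection{Main results}

\begin{theorem}[Isolation of the second eigenspace]
\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds for every $n\geq5$.
\begin{enumerate}[label=(\alph*),wide]
\item \label{item:uniform} $\displaystyle \rho_n\geq1+\max\Bigl\{c,\ \frac1{3n(n-3)}\Bigr\}$.
\item \label{item:sharp} $\displaystyle 2-\frac{C}{\log^2n}\leq\rho_n\leq2-\frac{c}{\log^2n}$.
\end{enumerate}
\end{theorem}

Thus every eigenvalue of the interchange process in the interval $(0,\rho_n\gamma)$ is an eigenvalue of $\cL_G$, with its multiplicity multiplied by $n-1$.
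The theorem of \cite{BC} is this statement for the single eigenvalue $\gamma$, and our proof does not use it.

The next theorem treats each shape separately.

\begin{theorem}[All shapes]
\label{thm:shapes}
There is an absolute constant $C$ such that, for every $\mu\vdash n$ with $k=n-\mu_1\geq1$,
\[
\max\Bigl\{\frac1{288},\ 1-\frac{C}{(\log(n/k))^{1/5}}\Bigr\}\leq\frac{\rho(\mu)}{k}\leq1.
\]
\end{theorem}

In particular $\rho(\mu)\sim k$ whenever $k=o(n)$.
This range cannot be enlarged, because the complete graph gives $\rho((n-k,k))\leq k(n-k+1)/n$.
The bound $1/288$ comes from a general principle.

\begin{theorem}[Comparison]
\label{thm:compare}
Let $G$ and $H$ be weighted graphs on $[n]$.
If $\cL_H\preceq\cL_G$, then $L_H\preceq144\,L_G$.
In particular, $(\gamma/n)L_{K_n}\preceq144\,L_G$.
\end{theorem}

The last assertion is the conjecture of Hermon and Salez.
Part~\ref{item:IP} of the following corollary is Oliveira's conjecture.

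\begin{corollary}
\label{cor:mix}
Let $G$ be a connected weighted graph on $[n]$.
\begin{enumerate}[label=(\alph*),wide]
\item \label{item:IP} At time $288\gamma^{-1}(1+\log n)$, the interchange process is within total variation distance $1/4$ of equilibrium.
\item \label{item:EX} Fix $\varepsilon>0$. At time $(\frac12+\varepsilon)\gamma^{-1}\log n$, the total variation distance of the exclusion process from equilibrium tends to $0$ as $n\to\infty$, uniformly in $G$, the number of particles, and the initial state.
\end{enumerate}
\end{corollary}

\begin{proof}
We use $4d_{\mathrm{TV}}^2\leq\chi^2$.
The shapes with $\mu_1=n-k$ satisfy $\sum(\dim S^\mu)^2\leq\binom nk^2k!\leq n^{2k}/k!$.
At the time $t$ in \ref{item:IP}, Plancherel's formula and Theorem~\ref{thm:shapes} give
\[
\chi^2\leq\sum_{\mu\neq(n)}(\dim S^\mu)^2e^{-2t\rho(\mu)\gamma}\leq\sum_{k\geq1}\frac{e^{-2k}}{k!}<\frac14.
\]
For the exclusion process, \cite[Corollary 5]{HKS} gives
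\[
\chi^2\leq\sum_{1\leq k\leq n/2}\binom nk\exp\bigl(-2t\lambda_{\min}(L_G,S^{(n-k,k)})\bigr).
\]
Take $t$ as in \ref{item:EX} and $n$ large.
By Theorem~\ref{thm:shapes}, the $k$th term is at most $n^{-\varepsilon k}$ if $k\leq n^{1-1/600}$, and at most $(e\,n^{1/600-1/288})^k$ otherwise.
\end{proof}

The constant $\frac12$ in \ref{item:EX} is optimal, by the cutoff theorem of \cite{HKS}.

\begin{remark}
We do not determine the best constant in Theorem~\ref{thm:main}\ref{item:uniform}, and we do not expect the exponent $1/5$ to be optimal.
The best constant in Theorem~\ref{thm:compare} lies between $2$ and $144$.
For the lower bound, take for $G$ the $4$-cycle and for $H$ its two diagonals, both with unit weights, and test on the vector of Example~\ref{ex:cycle}.
\end{remark}

\section{Three uses of the octopus inequality}

The octopus inequality \cite[Theorem 2.3]{CLR} states that, for every $f$, every vertex $x$, and every probability vector $w$ on $[n]\setminus\{x\}$,
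\begin{equation}
\label{eq:octopus}
\sum_{y<z}w_yw_z\,d_f(y,z)\leq\sum_yw_y\,d_f(x,y).
\end{equation}
Optimizing over $w$ supported on two vertices shows that $\sqrt{d_f}$ satisfies the triangle inequality.

\subsection{Extension}

\begin{lemma}
\label{lem:extend}
Let $v$ be a contraction for $f$ on a nonempty set $Y$, and let $x\notin Y$.
There is a probability vector $w$ on $Y$ for which
\[
s(w):=\sum_yw_y\,d_f(x,y)-\sum_{y<z}w_yw_z\|v_y-v_z\|^2\geq0,
\]
and setting $v_x=\sum_yw_yv_y+\sqrt{s(w)}\,e$, with $e$ a unit vector in a new orthogonal direction, gives a contraction on $Y\cup\{x\}$.
Consequently, every contraction extends to $[n]$.
\end{lemma}

\begin{proof}
This is Kirszbraun's argument.
Let $\xi$ minimize the convex function $\Phi(\xi)=\max_{y\in Y}(\|\xi-v_y\|^2-d_f(x,y))$.
Since $0$ is a subgradient at $\xi$, we have $\xi=\sum_yw_yv_y$ for a probability vector $w$ supported on the indices attaining the maximum.
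Averaging over $w$ gives $\Phi(\xi)=-s(w)$, and $s(w)\geq0$ by \eqref{eq:octopus}.
Hence $\|\xi-v_y\|^2+s(w)\leq d_f(x,y)$ for all $y\in Y$.
\end{proof}

\subsection{Smoothing}

\begin{lemma}[{\cite[Proposition 3]{HKS}}]
\label{lem:smooth}
Let $t>0$ and $P=e^{-t\cL_G}$, and let $G_t$ be the graph with weights $P_{xy}/t$ for $x\neq y$.
Then $L_{G_t}\preceq L_G$.
\end{lemma}

The matrix $P$ is symmetric and stochastic, with positive entries.
So the total weight at each vertex of $G_t$ is at most $1/t$.
If $G$ has gap $1$, then $G_t$ has gap $(1-e^{-t})/t\in[1-t/2,1]$.

\subsection{Branching}

We use an averaged form of the induction in \cite{CLR}.

\begin{lemma}
\label{lem:branch}
For $\mu\vdash n$ with $n\geq3$,
\[
\rho(\mu)\geq\sum_{\mu'=\mu-\Box}\frac{\dim S^{\mu'}}{\dim S^\mu}\,\rho(\mu').
\]
\end{lemma}

\begin{proof}
Let $H_x$ be the graph on $[n]\setminus\{x\}$ with weights $c_{yz}+c_{xy}c_{xz}/\sum_uc_{xu}$.
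Then $L_{H_x}\preceq L_G$ by \eqref{eq:octopus}, and the gap of $H_x$ is at least $\gamma$ \cite{CLR}.
Let $\Pi_{x,\mu'}$ be the projection of $S^\mu$ onto the summand $S^{\mu'}$ of its restriction to the stabilizer of $x$.
For $f\in S^\mu$ we get
\[
\cE_G(f)\geq\gamma\sum_{\mu'}\rho(\mu')\|\Pi_{x,\mu'}f\|^2.
\]
Now average over $x$.
The operator $\frac1n\sum_x\Pi_{x,\mu'}$ commutes with $\Sn$, so it is a scalar, and its trace shows that the scalar is $\dim S^{\mu'}/\dim S^\mu$.
\end{proof}

\section{Proof of the main theorem}

We treat $n=5$, then all $n\geq6$ by induction, and then the two bounds for large $n$.
The lower bound for large $n$ relies on Theorem~\ref{thm:shapes} and Proposition~\ref{prop:two}, which are proved independently in Sections~\ref{sec:embed}--\ref{sec:dilute}.

\subsection{The case $n=5$}

\begin{proposition}
\label{prop:five}
$\rho_5\geq31/30$.
\end{proposition}

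\begin{proof}
Hooks are covered by \eqref{eq:hook}, and Lemma~\ref{lem:branch} gives $\rho((2,2,1))\geq\frac25+\frac35\cdot2$.
It remains to treat a unit vector $f\in S^{(3,2)}$.
Under the stabilizer of a vertex, write $f=f'+f''\in S^{(2,2)}\oplus S^{(3,1)}$.
The average of $\|f'\|^2$ over the five vertices is $2/5$, so we may assume that $\|f'\|^2\geq2/5$ for the vertex $5$.
On $[4]$ we have $d_f=d_{f'}+d_{f''}$.
Moreover $d_{f''}(y,z)=(\phi_y-\phi_z)^2$ for a mean-zero $\phi\in\R^4$ with $\|\phi\|=\|f''\|$.

As a $4\times4$ matrix, $f'$ is constant on each of the three perfect matchings of $[4]$, and the three values sum to zero.
By \eqref{eq:dF}, $d_{f'}$ is also constant on each matching.
Its values are $a^2$, $b^2$ and $(a+b)^2$ for some $a\geq b\geq0$, and $\|f'\|^2=\frac23(a^2+ab+b^2)$.
Relabel so that the third matching is $\{13,24\}$.
Place $1,2,3,4$ in cyclic order at the corners of an $a\times b$ rectangle centered at the origin, matching the side lengths to $\sqrt{d_{f'}}$, and append the coordinate $\phi$.
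The resulting map $v$ has $\|v_y-v_z\|^2=d_f(y,z)$ on the sides and $\|v_y-v_z\|^2=d_f(y,z)-2ab$ on the diagonals.
It has mean zero, and
\[
\sum_{y\leq4}\|v_y\|^2=a^2+b^2+\|f''\|^2=1+\tfrac13(a-b)^2.
\]

Extend $v$ to the vertex $5$ by Lemma~\ref{lem:extend}.
By \eqref{eq:octopus}, $s(w)\geq2ab(w_1w_3+w_2w_4)$.
Therefore
\begin{align*}
\|v_5\|^2&\geq\tfrac{b^2}2\bigl((w_1-w_3)^2+(w_2-w_4)^2\bigr)+2b^2(w_1w_3+w_2w_4)\\
&=\tfrac{b^2}2\bigl((w_1+w_3)^2+(w_2+w_4)^2\bigr)\geq\tfrac{b^2}4.
\end{align*}
It follows that
\[
\Var(v)-1\geq\tfrac13(a-b)^2+\tfrac15b^2\geq\tfrac1{18}(a^2+ab+b^2)=\tfrac1{12}\|f'\|^2\geq\tfrac1{30}.
\]
The second inequality holds because, with $h=a-b$, the difference of its two sides is the positive definite form $\frac5{18}h^2-\frac16bh+\frac1{30}b^2$.
\end{proof}

\subsection{Induction for $n\geq6$}

Set $\eta_n=1/(3n(n-3))$.
We claim that
\begin{equation}
\label{eq:explicit}
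\rho_n\geq1+\eta_n\qquad(n\geq5).
\end{equation}
The base case is Proposition~\ref{prop:five}.
Let $n\geq6$.
If $n-\mu_1\geq3$, every $\mu-\Box$ has at least two boxes below its first row, and Lemma~\ref{lem:branch} gives $\rho(\mu)\geq\rho_{n-1}\geq1+\eta_n$.
The shape $(n-2,1^2)$ is covered by \eqref{eq:hook}.
Finally, $\dim S^{(n-2,2)}=n(n-3)/2$, so Lemma~\ref{lem:branch} gives
\[
\rho\bigl((n-2,2)\bigr)-1\geq\frac{(n-1)(n-4)}{n(n-3)}\,\eta_{n-1}=\eta_n.
\]

\subsection{The upper bound}

We keep the $4$-cycle of Example~\ref{ex:cycle}, but join it to the rest of the graph through about $\log n$ scales.

\begin{proposition}
\label{prop:upper}
There is an absolute $c>0$ such that $\rho((n-2,2))\leq2-c/\log^2n$ for all $n\geq5$.
\end{proposition}

\begin{proof}
By Example~\ref{ex:cycle} we may assume $n\geq64$.
Choose $m\geq1$ with $4^{m+2}\leq n<4^{m+3}$.
Partition $[n]$ into classes $V_{i,j}$ of size $4^j$, for $i\in\mathbb Z/4\mathbb Z$ and $0\leq j\leq m$, and a remaining class $V_*$, also denoted $V_{i,m+1}$.
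Put
\[
u_0=1,\qquad u_j=\frac{2^{-j}}{\sqrt m}\quad(1\leq j\leq m),\qquad u_{m+1}=0,
\qquad
C_j=\frac{\sum_{l\leq j}4^lu_l}{u_j-u_{j+1}}.
\]
Note that $\sum_j4^ju_j^2=2$.
For $0\leq j\leq m$, join $V_{i,j}$ to $V_{i,j+1}$ by one edge of weight $C_j$.
Join the four vertices $V_{i,0}$ in a cycle with weight $\varepsilon$, to be chosen below.
Give all pairs inside a class the weight $R$.
As $R\to\infty$, the gap converges to the minimum of $\cE_G(\phi)/\Var(\phi)$ over nonconstant $\phi$ that are constant on classes.

Normalize such a $\phi$ to vanish on $V_*$.
Write its value on $V_{i,j}$ as $u_j\psi_{i,j}$, and put $a_i=\psi_{i,0}$.
Apply to each edge $V_{i,j}V_{i,j+1}$ the identity
\[
(u\psi-u'\psi')^2=uu'(\psi-\psi')^2+(u-u')(u\psi^2-u'\psi'^2),
\]
and sum by parts.
This gives
\begin{equation}
\label{eq:ground}
\cE_G(\phi)-\Var(\phi)=\mathcal D+\mathcal M+\varepsilon\sum_i(a_i-a_{i+1})^2,
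\end{equation}
where
\[
\mathcal D=\sum_i\sum_{j<m}C_ju_ju_{j+1}(\psi_{i,j}-\psi_{i,j+1})^2,
\qquad
\mathcal M=\frac1n\Bigl(\sum_x\phi_x\Bigr)^2.
\]
For $j<m$ we have $C_ju_ju_{j+1}\geq4^ju_ju_{j+1}\geq1/(2m)$.
By Cauchy--Schwarz, $(\psi_{i,j}-a_i)^2\leq2m^2\mathcal D$ for all $i,j$.
Hence
\[
\Var(\phi)\leq\|\phi\|^2\leq\tfrac{20}9\sum_ia_i^2+O(m^2\mathcal D).
\]
Next, $\sum_x\phi_x=Z\sum_i\bar\psi_i$, where $\bar\psi_i$ is a convex combination of the $\psi_{i,j}$ and $Z=\sum_j4^ju_j$ satisfies $Z^2/n\geq1/(64m)$.
Thus $(\sum_ia_i)^2=O(m\mathcal M+m^2\mathcal D)$.
Since $2\sum_ia_i^2\leq\sum_i(a_i-a_{i+1})^2+\frac12(\sum_ia_i)^2$, there is an absolute $C_1\geq1$ with
\[
\tfrac9{10}\Var(\phi)\leq\sum_i(a_i-a_{i+1})^2+C_1m^2(\mathcal D+\mathcal M).
\]
Choose $\varepsilon=1/(C_1m^2)$.
By \eqref{eq:ground}, the limiting gap is at least $1+\frac9{10}\varepsilon$.

Let $\alpha$ equal $u_j/2$ on $V_{0,j}$, $-u_j/2$ on $V_{2,j}$, and zero elsewhere.
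Define $\beta$ in the same way from $V_{1,j}$ and $V_{3,j}$.
These are mean-zero unit vectors with disjoint supports, and each has energy $1+\varepsilon$ by \eqref{eq:ground}.
So $F=\alpha\beta^\tp+\beta\alpha^\tp$ is a unit vector of $S^{(n-2,2)}$.
It equals $\pm\frac14$ on the four edges of the cycle and vanishes on all other edges.
By \eqref{eq:dF},
\[
\cE_G(F)=\cE_G(\alpha)+\cE_G(\beta)-2\sum_{x<y}c_{xy}F_{xy}^2=2+\tfrac32\varepsilon
\]
for every $R$.
Hence $\rho((n-2,2))\leq(2+\frac32\varepsilon)/(1+\frac9{10}\varepsilon)\leq2-\frac1{10}\varepsilon$.
\end{proof}

\subsection{The lower bound for large $n$}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound in \ref{item:sharp} is Proposition~\ref{prop:upper}.
For the lower bound we may assume that $n$ is large.
Let $k=n-\mu_1$.
Theorem~\ref{thm:shapes} gives $\rho(\mu)\geq k/288\geq2$ if $k\geq576$, and $\rho(\mu)\geq3-o(1)$ if $3\leq k<576$.
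The shape $(n-2,1^2)$ is covered by \eqref{eq:hook}, and the shape $(n-2,2)$ by Proposition~\ref{prop:two}.
This proves \ref{item:sharp}.
Part~\ref{item:uniform} follows from \ref{item:sharp} and \eqref{eq:explicit}.
\end{proof}

\section{Euclidean embedding and comparison}
\label{sec:embed}

Fix $f\in\R[\Sn]$ and write $\delta=\sqrt{d_f}$.
We show that $\delta$ is Euclidean up to a constant factor.
Matrix norms in this section are Hilbert--Schmidt norms.
We need the inequality of Araki and Yamagami \cite{AY}: for real matrices of the same size,
\begin{equation}
\label{eq:AY}
\bigl\|(MM^\tp)^{1/2}-(NN^\tp)^{1/2}\bigr\|\leq\sqrt2\,\|M-N\|.
\end{equation}

\begin{lemma}
\label{lem:reduced}
For every $Z\subseteq[n]$ there is a contraction $a^Z$ for $f$ on $[n]$ such that
\[
\|a^Z_x-a^Z_y\|^2\geq\tfrac18\bigl(\delta(x,z)-\delta(y,z)\bigr)^2
\qquad(x,y\notin Z,\ z\in Z).
\]
\end{lemma}

\begin{proof}
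We may assume $Z\neq[n]$.
Let $\Sn$ act on $(\R^n)^{\otimes n}$ by permuting the factors.
The orbit of $e_1\otimes\cdots\otimes e_n$ spans an isometric copy of the regular representation, so we may regard $f$ as a tensor.
For $x\notin Z$, arrange its entries in a matrix $M_x$ as follows.
The rows are indexed by the tensor indices at the positions in $Z$, followed by the index at position $x$.
The columns are indexed by the remaining tensor indices.
Put $R_x=(M_xM_x^\tp)^{1/2}$.
All the $R_x$ act on the same space $(\R^n)^{\otimes Z}\otimes\R^n$.

Let $x,y\notin Z$, and let $N$ be formed from $(x,y)f$ as $M_x$ was formed from $f$.
Then $N$ equals $M_y$ up to a permutation of columns, and $\|M_x-N\|^2=2d_f(x,y)$.
By \eqref{eq:AY}, $\|R_x-R_y\|^2\leq4d_f(x,y)$.
So $a^Z_x=R_x/2$ is a contraction on $[n]\setminus Z$, and we extend it to $[n]$ by Lemma~\ref{lem:extend}.

For $z\in Z$, let $\Pi$ be the orthogonal projection onto the tensors that are antisymmetric in the factor $z$ and the last factor.
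Then $\|\Pi R_x\|^2=\|\Pi M_x\|^2=d_f(x,z)/2$ for every $x\notin Z$.
Hence
\[
\|R_x-R_y\|\geq\bigl|\|\Pi R_x\|-\|\Pi R_y\|\bigr|=\frac{|\delta(x,z)-\delta(y,z)|}{\sqrt2}.\qedhere
\]
\end{proof}

This map separates two vertices when one of them has a close neighbor in $Z$.
For vertices without close neighbors we use the distance to a random set, as in Bourgain's embedding \cite{Bourgain}.

\begin{proposition}
\label{prop:embed}
There is a map $v$ from $[n]$ to a Euclidean space such that
\[
\tfrac1{144}\,d_f(x,y)\leq\|v_x-v_y\|^2\leq d_f(x,y)\qquad(x,y\in[n]).
\]
\end{proposition}

\begin{proof}
Put $b^Z_x=\min_{z\in Z}\delta(x,z)$, with $b^\emptyset=0$.
Each $b^Z$ is a contraction by the triangle inequality.
Let $Z$ be a uniformly random subset of $[n]$.
Taking a weighted direct sum, we obtain a contraction $v$ with
\[
\|v_x-v_y\|^2=\tfrac23\,\mathbb E\|a_x^Z-a_y^Z\|^2+\tfrac13\,\mathbb E(b^Z_x-b^Z_y)^2.
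\]
Fix $x\neq y$.
Let $z\neq x$ minimize $r=\delta(x,z)$, and put $h=(\delta(x,y)-2r)_+$.
With probability $1/4$ we have $y\in Z$ and $x\notin Z$, and then $b_x^Z-b_y^Z\geq r$.
If $h>0$, then $z\neq y$ and $\delta(y,z)-\delta(x,z)\geq h$.
With probability $1/8$ we have $z\in Z$ and $x,y\notin Z$, and then Lemma~\ref{lem:reduced} applies.
In all cases
\[
\|v_x-v_y\|^2\geq\frac{h^2}{96}+\frac{(2r)^2}{48}\geq\frac{(h+2r)^2}{144}\geq\frac{d_f(x,y)}{144}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
With $v$ as in Proposition~\ref{prop:embed},
\[
\cE_H(f)\leq144\,\cE_H(v)\leq144\,\cE_G(v)\leq144\,\cE_G(f).
\]
The last assertion follows because $(\gamma/n)\cL_{K_n}\preceq\cL_G$.
\end{proof}

By \cite{DS}, $L_{K_n}$ acts on $S^\mu$ as the scalar $\binom n2-\sum_{(i,j)\in\mu}(j-i)$.
The sum is at most $\sum_i\binom{\mu_i}2\leq n(\mu_1-1)/2$, so the scalar is at least $nk/2$, where $k=n-\mu_1$.
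For fixed $k$ the scalar is largest for the hook, where it equals $nk$.
Together with Theorem~\ref{thm:compare}, this proves
\begin{equation}
\label{eq:crude}
k/288\leq\rho(\mu)\leq k.
\end{equation}

\section{The $(n-2,2)$ sector}
\label{sec:two}

By \eqref{eq:dF}, the map $x\mapsto F_x$ fails to be a contraction only because of the term $2F_{xy}^2$.
This term is harmless where the entries of $F$ are small.
The large entries form a sparse matrix, for which we construct a different map.

\subsection{Sparse nonnegative matrices}

\begin{lemma}
\label{lem:sparse}
Let $Q$ be a symmetric nonnegative matrix with zero diagonal and at most $D$ nonzero entries in each row.
There is a contraction $g$ for $Q$ on $[n]$ such that $\|g_x\|=\|Q_x\|$ for all $x$, and each coordinate of $g$ is nonzero on at most $D(D+1)$ vertices.
\end{lemma}

\begin{proof}
Put $B_{xy}=Q_{xy}^2$, and $N(\nu)=(\nu^\tp B\nu)^{1/2}$ for $\nu\in\R_+^n$.
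Let $\widehat N(\nu)$ be the maximum of $\sum_\omega N(\nu_\omega)$ over finite decompositions $\nu=\sum_\omega\nu_\omega$ in $\R_+^n$.
The maximum is attained, because $N$ is homogeneous and its graph over the simplex has compact convex hull.
Fix an optimal decomposition $\one=\sum_\omega\nu_\omega$.

We may assume that each $\nu_\omega$ is supported on a clique of the graph $\{xy:B_{xy}>0\}$, by a variant of the argument of Motzkin and Straus \cite{MS}.
Indeed, suppose that $\nu=\nu_0+\nu'+\nu''$, where $\nu'$ and $\nu''$ are the parts of $\nu$ at two vertices $x\neq y$ with $B_{xy}=0$.
Choose $\alpha\in[0,1]$ with $\nu_0^\tp B\nu'=\alpha\,\nu_0^\tp B(\nu'+\nu'')$.
Then
\[
N(\alpha\nu_0+\nu')=\alpha N(\nu),\qquad N\bigl((1-\alpha)\nu_0+\nu''\bigr)=(1-\alpha)N(\nu).
\]
So $\nu$ can be split, without loss, into two vectors of smaller support.

Define $g_x(\omega)=\sqrt{(B\nu_\omega)_x}$.
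The assertions about norms and supports are now clear.
By \eqref{eq:dF}, it remains to prove that, for $x\neq y$,
\begin{equation}
\label{eq:inner}
\langle g_x,g_y\rangle\geq\sum_zQ_{xz}Q_{yz}+Q_{xy}^2.
\end{equation}
If $Q_{xy}=0$, this is the Cauchy--Schwarz inequality for each $\omega$.
So assume $Q_{xy}>0$.

The function $\widehat N$ is concave and homogeneous, so it has a supergradient $m$ at the interior point $\one$.
Thus $N(\nu)\leq\langle m,\nu\rangle$ on $\R_+^n$, with equality at each $\nu_\omega$.
In other words, each $\nu_\omega$ minimizes $\langle m,\nu\rangle^2-\nu^\tp B\nu$ over $\R_+^n$.
The first-order conditions say that, for every vertex $z$,
\begin{equation}
\label{eq:KKT}
g_z(\omega)^2\leq m_zN(\nu_\omega),\qquad\text{with equality if }\nu_\omega(z)>0.
\end{equation}
In particular $m_x,m_y>0$.
Put $\kappa=\sqrt{m_y/m_x}$.
We claim that, for each $\omega$,
\begin{equation}
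\label{eq:coordinate}
g_x(\omega)g_y(\omega)\geq\sum_z\nu_\omega(z)Q_{xz}Q_{yz}+\tfrac12Q_{xy}^2\bigl(\kappa\,\nu_\omega(y)+\kappa^{-1}\nu_\omega(x)\bigr).
\end{equation}
If the left side is positive, put $\theta=g_y(\omega)/g_x(\omega)$ and write it as
\[
\tfrac12\sum_z\nu_\omega(z)\bigl(\theta Q_{xz}^2+\theta^{-1}Q_{yz}^2\bigr).
\]
For $z\neq x,y$ use the arithmetic--geometric mean inequality.
For the other two terms, \eqref{eq:KKT} gives $\theta\geq\kappa$ if $\nu_\omega(y)>0$, and $\theta\leq\kappa$ if $\nu_\omega(x)>0$.
If instead $g_x(\omega)=0$, say, then $\nu_\omega(z)Q_{xz}=0$ for all $z$, and in particular $\nu_\omega(y)=0$.
Also $\nu_\omega(x)=0$, since otherwise $g_y(\omega)>0$, and \eqref{eq:KKT} would give $N(\nu_\omega)>0$ and then $g_x(\omega)>0$.
So both sides of \eqref{eq:coordinate} vanish.
Summing \eqref{eq:coordinate} over $\omega$ and using $\kappa+\kappa^{-1}\geq2$ gives \eqref{eq:inner}.
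\end{proof}

\subsection{Separating large and small entries}

\begin{proposition}
\label{prop:two}
There is an absolute $C$ such that $\rho((n-2,2))\geq2-C/\log^2n$.
\end{proposition}

\begin{proof}
Let $n$ be large, scale $G$ to have gap $1$, and put $t=1/\log^2n$.
By Lemma~\ref{lem:smooth} we may replace $G$ by $G_t$, whose gap we denote by $\gamma\geq1-t/2$.
Let $F\in S^{(n-2,2)}$ be a unit vector and put $r_x=\|F_x\|$, so that $\sum_xr_x^2=2$.
By \eqref{eq:dF}, $(r_x-r_y)^2\leq d_F(x,y)$.

Let $\vartheta(s)$ equal $0$ for $s\leq n^{-1/4}$, equal $\pi/2$ for $s\geq n^{-1/8}$, and be affine in $\log s$ in between, with slope $\tau=4\pi/\log n$.
Define
\[
\theta_{xz}=\vartheta\Bigl(\frac{F_{xz}^2}{r_x^2+r_z^2}\Bigr),
\qquad
F'_{xz}=F_{xz}\cos\theta_{xz},
\qquad
Q_{xz}=|F_{xz}|\sin\theta_{xz},
\]
with $\theta_{xz}=0$ when $F_{xz}=0$.
Then $\|F'\|^2+\|Q\|^2=1$.
Each row of $Q$ and of $F-F'$ has at most $D=n^{1/4}$ nonzero entries, and $(F'_{xz})^2\leq n^{-1/8}(r_x^2+r_z^2)$.

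We first bound the cost of this splitting.
Fix $x\neq y$.
For $z\neq x,y$,
\[
(F'_{xz}-F'_{yz})^2+(Q_{xz}-Q_{yz})^2\leq(F_{xz}-F_{yz})^2+(F_{xz}F_{yz})_+\,(\theta_{xz}-\theta_{yz})^2.
\]
When $F_{xz}F_{yz}>0$,
\[
(\theta_{xz}-\theta_{yz})^2\leq8\tau^2\bigl(\log^2(F_{xz}/F_{yz})+\log^2(r_x/r_y)\bigr).
\]
Sum over $z$, using $ab\log^2(a/b)\leq(a-b)^2$ for $a,b>0$ and $\sum_z|F_{xz}F_{yz}|\leq r_xr_y$.
We obtain
\begin{equation}
\label{eq:split}
d_{F'}(x,y)+d_Q(x,y)\leq(1+16\tau^2)\,d_F(x,y).
\end{equation}

Since $F$ has zero column sums, Cauchy--Schwarz gives $\|\sum_xF'_x\|^2\leq2D$.
Also $2\sum_{x<y}c_{xy}(F'_{xy})^2\leq4n^{-1/8}/t$.
Applying \eqref{eq:poincare} to the rows of $F'$, and using \eqref{eq:dF}, we get
\[
\cE_G(F')\geq2\gamma\bigl(\|F'\|^2-D/n\bigr)-4n^{-1/8}/t.
\]
The map $g$ of Lemma~\ref{lem:sparse} satisfies $\|\sum_xg_x\|^2\leq2D(D+1)$, so
\[
\cE_G(Q)\geq2\gamma\bigl(\|Q\|^2-D(D+1)/n\bigr).
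\]
Adding these bounds and using \eqref{eq:split} gives $\cE_G(F)\geq2-O(1/\log^2n)$.
\end{proof}

\section{Shapes with a long first row}
\label{sec:dilute}

In view of \eqref{eq:crude}, Theorem~\ref{thm:shapes} reduces to the following statement.

\begin{proposition}
\label{prop:dilute}
If $k=n-\mu_1\geq1$ and $T=\log(n/k)$ exceeds an absolute constant, then $\rho(\mu)\geq k(1-O(T^{-1/5}))$.
\end{proposition}

Throughout this section put $t=T^{-1/5}$ and $\ell=T^{4/5}$.
Scale $G$ to have gap $1$, and replace it by $G_t$ as in Lemma~\ref{lem:smooth}.
Thus $c_{xy}=P_{xy}/t$ and $\gamma\in[1-t/2,1]$.
We measure proximity by the symmetric stochastic matrix
\[
W=\sum_{m\geq0}2^{-m-1}P^m,\qquad\text{which satisfies}\quad P\leq4W,\quad PW\leq2W
\]
entrywise.
A set $B\subseteq[n]$ is \emph{$\zeta$-bound} if $\sum_{y\in B\setminus\{x\}}W_{xy}>\zeta$ for every $x\in B$.
Let $\Omega_m$ be the set of $m$-tuples of distinct vertices.

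We shall split the particles into a bound set and a remainder.
Each bound particle costs about $\gamma$ because particles quickly disperse.
Each remaining particle costs about $\gamma$ by the Poincar\'e inequality.

\subsection{Bound particles}

\begin{lemma}
\label{lem:bound}
Let $1\leq m\leq k$ and $e^{-\ell}\leq\zeta\leq1$.
If $g\colon\Omega_m\to\R$ is supported on tuples whose entries form a $\zeta$-bound set, then $\cE_G(g)\geq m\gamma(1-O(t))\|g\|^2$.
\end{lemma}

\begin{proof}
Let $\|g\|=1$ and $s=T/(2\gamma)$, and let $\eta_s$ be the $m$-particle exclusion process at time $s$.
By Jensen's inequality and the symmetry of the transition kernel,
\begin{equation}
\label{eq:schur}
e^{-s\cE_G(g)}\leq\langle g,e^{-sL_G}g\rangle\leq\max_{\eta_0}\mathbb P(\eta_s\text{ is $\zeta$-bound}).
\end{equation}
Fix $\eta_0$, and put $u=e^{-s\cL_G}\one_{\eta_0}$ and $\theta=e^{-T/2}$.
Then $\|u\|^2\leq m^2/n+me^{-2\gamma s}\leq2m\theta^2$.
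Liggett's correlation inequality \cite[Chapter VIII, Proposition 1.7]{Liggett}, with self-duality, gives
\begin{equation}
\label{eq:liggett}
\mathbb P(A\subseteq\eta_s)\leq\prod_{x\in A}u_x\qquad(A\subseteq[n]).
\end{equation}
Put $M=(\zeta t)^{-1/2}$ and $U=\{x:u_x>M\theta\}$, so that $|U|\leq2m\zeta t$.

Let $B$ be a $\zeta$-bound set of size $m$.
At most $2|U|/\zeta$ vertices $x$ satisfy $\sum_{y\in U}W_{xy}>\zeta/2$.
So at least $m_0=m(1-6t)$ vertices $x\in B\setminus U$ have total $W$-weight more than $\zeta/2$ to the other vertices of $B\setminus U$.
Let each such $x$ independently point to another vertex $y\in B\setminus U$, with probability proportional to $W_{xy}$.
This probability is at most $2W_{xy}/\zeta$.
A minimal edge cover of the graph formed by the pointers is a \emph{star forest}, meaning a union of disjoint stars with at least one edge each, and it covers at least $m_0$ vertices.
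A given star forest $\mathcal F$ is contained in this graph with probability at most $\prod_{xy\in\mathcal F}(4W_{xy}/\zeta)$.
Hence these products sum to at least $1$ over the star forests in $B\setminus U$ that cover at least $m_0$ vertices.
By \eqref{eq:liggett},
\[
\mathbb P(\eta_s\text{ is $\zeta$-bound})\leq\sum_{\mathcal F}\prod_{xy\in\mathcal F}\frac{4W_{xy}}\zeta\prod_{x\in V(\mathcal F)}\tilde u_x,
\qquad\tilde u=u\one_{[n]\setminus U},
\]
where $\mathcal F$ ranges over the star forests with $|V(\mathcal F)|\geq m_0$.

Put $\Lambda=\zeta/(4M\theta)$.
Then $\log\Lambda=T/2-O(\ell)>0$.
Give each covered vertex an extra factor $\Lambda$, and drop the requirement that the stars be disjoint.
The last sum is then at most $\Lambda^{-m_0}e^{\Sigma}$, where $\Sigma$ bounds the total weight of single stars:
\[
\Sigma=\sum_x\Lambda\tilde u_x\bigl(e^{4\Lambda(W\tilde u)_x/\zeta}-1\bigr)
\leq\frac{8\Lambda^2}\zeta\langle\tilde u,W\tilde u\rangle
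\leq\frac{16\Lambda^2m\theta^2}\zeta\leq m.
\]
Here we used $4\Lambda(W\tilde u)_x/\zeta\leq1$.
Now \eqref{eq:schur} gives $s\cE_G(g)\geq m_0(T/2-O(\ell))-m$, and the lemma follows because $\ell/T=t$.
\end{proof}

\subsection{Localization}

By Young's rule, $S^\mu$ occurs in $\R^{\Omega_k}$ but not in $\R^{\Omega_{k-1}}$.
We may therefore take a unit vector $f\in S^\mu$ to be a function on $\Omega_k$ whose sum over any one coordinate vanishes; see also \cite[Section 5]{Alon}.
Extend $f$ by zero to $[n]^k$.

A union of $\zeta$-bound sets is $\zeta$-bound.
So each $\bx\in\Omega_k$ has a largest set of labels $J(\bx)\subseteq[k]$, possibly empty, whose positions form a $\zeta$-bound set.
Put $f_J=f\one_{\{J(\bx)=J\}}$.

\begin{lemma}
\label{lem:localize}
There is $\zeta\in[e^{-\ell},1]$ such that
\[
\sum_J\cE_G(f_J)\leq\cE_G(f)+O(kt)
\quad\text{and}\quad
\sum_{\bx}f(\bx)^2\sum_{\{i,j\}\not\subseteq J(\bx)}c_{x_ix_j}=O(kt).
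\]
\end{lemma}

\begin{proof}
Given $\bx$, order the labels by repeatedly removing one whose total $W$-weight to the other remaining labels is least.
Write $i\succ j$ if $i$ is removed after $j$, and put $s_j=\sum_{i\succ j}W_{x_ix_j}$.
This order does not depend on $\zeta$.
The labels from the first one with $s_j>\zeta$ onward form a bound set, and the earliest label $j$ of any nonempty bound set has $s_j>\zeta$.
So $J(\bx)$ is a final segment of the order, and $s_j\leq\zeta$ for $j\notin J(\bx)$.
Consequently
\[
\beta(\bx):=\frac1\zeta\sum_{\{i,j\}\not\subseteq J(\bx)}W_{x_ix_j}=\frac1\zeta\sum_{j\notin J(\bx)}s_j
\qquad\text{satisfies}\qquad
\int_0^\infty\beta(\bx)\frac{d\zeta}\zeta\leq k.
\]

For an edge $e$, let $e\bx$ be the tuple obtained by transposing its endpoints, and put
\[
q(\bx)=\sum_ec_e\one_{\{J(e\bx)\not\subseteq J(\bx)\}}.
\]
Let $s_j^e$ be the sum defining $s_j$, evaluated at $e\bx$ but with the order belonging to $\bx$.
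If $J(e\bx)\not\subseteq J(\bx)$, the earliest label $j$ of $J(e\bx)$ satisfies $s_j\leq\zeta<s_j^e$.
This $j$ is not the last label, so $s_j>0$, and the interval $[s_j,s_j^e)$ has $d\zeta/\zeta$-measure at most $(s_j^e-s_j)_+/s_j$.
The term $W_{x_ix_j}$ changes only if $e$ contains exactly one of $x_i,x_j$.
Hence
\[
\sum_ec_e(s_j^e-s_j)_+\leq\frac2t\sum_{i\succ j}(PW)_{x_ix_j}\leq\frac{4s_j}t,
\qquad\text{and so}\qquad
\int_0^\infty q(\bx)\frac{d\zeta}\zeta\leq\frac{4k}t.
\]
We can therefore choose $\zeta\in[e^{-\ell},1]$ with $\sum_{\bx}f(\bx)^2(\beta(\bx)+tq(\bx))\leq5k/\ell$.

The second assertion now follows from $c_{xy}\leq4W_{xy}/t$.
For the first, note that the total rate of moves from any tuple is at most $k/t$.
If $J(e\bx)\neq J(\bx)$, one of these sets is not contained in the other.
By symmetry and Cauchy--Schwarz,
\begin{align*}
\sum_J\cE_G(f_J)-\cE_G(f)
&=\sum_{\bx,e}c_ef(\bx)f(e\bx)\one_{\{J(e\bx)\neq J(\bx)\}}\\
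&\leq2\Bigl(\sum_{\bx}f(\bx)^2q(\bx)\Bigr)^{1/2}\Bigl(\frac kt\Bigr)^{1/2}
\leq\frac{2\sqrt5\,k}{t\sqrt\ell}=O(kt).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dilute}]
Choose $\zeta$ by Lemma~\ref{lem:localize}.
For $I\subseteq[k]$, let $\cE^I$ be the energy on $\R^{[n]^k}$ when transpositions act only on the coordinates in $I$.
If $g$ is supported on $\Omega_k$ and $J\subseteq[k]$, then
\begin{equation}
\label{eq:decouple}
\cE^J(g)+\sum_{j\notin J}\cE^{\{j\}}(g)\leq\cE_G(g)+2\sum_{\bx}g(\bx)^2\sum_{\{i,j\}\not\subseteq J}c_{x_ix_j}.
\end{equation}
To see this, write $\cE_G(g)=\sum_{\bx,e}c_eg(\bx)(g(\bx)-g(e\bx))$, and expand the left side in the same way.
The terms agree unless $e=x_ix_j$ with $\{i,j\}\not\subseteq J$.
Such a term contributes $2c_eg(\bx)^2$ on the left, because both moves leave $\Omega_k$.
The corresponding terms of $\cE_G(g)$ have a nonnegative sum.

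Applying Lemma~\ref{lem:bound} with the coordinates outside $J$ fixed gives
\begin{equation}
\label{eq:heavy}
\cE^J(f_J)\geq|J|\gamma(1-O(t))\|f_J\|^2.
\end{equation}
Next fix a label $j$ and all coordinates other than $x_j$.
Whenever $j\notin J(\bx)$, the set $J(\bx)$ is the largest bound set among the other labels, and so does not depend on $x_j$.
Thus at most one $f_J$ with $j\notin J$ is nonzero as a function of $x_j$.
It agrees with $f$ except where $j\in J(\bx)$, which forces $\sum_{i\neq j}W_{x_ix_j}>\zeta$ and so happens for at most $k/\zeta$ values of $x_j$.
Since $f$ sums to zero in $x_j$, Cauchy--Schwarz and \eqref{eq:poincare} give, after summing over the other coordinates,
\begin{equation}
\label{eq:light}
\sum_{J\not\ni j}\cE^{\{j\}}(f_J)\geq\gamma\Bigl(\sum_{J\not\ni j}\|f_J\|^2-\frac k{\zeta n}\Bigr).
\end{equation}
Here $k/(\zeta n)\leq e^{\ell-T}=O(t)$.

Finally, sum \eqref{eq:decouple} over $g=f_J$, and use \eqref{eq:heavy}, \eqref{eq:light} and Lemma~\ref{lem:localize}.
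We obtain
\[
\cE_G(f)\geq\gamma\sum_J\bigl(|J|+(k-|J|)\bigr)\|f_J\|^2-O(kt)=k\bigl(1-O(t)\bigr).
\]
This proves the proposition, and with it Theorem~\ref{thm:shapes}.
\end{proof}

\end{document}
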